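# Integration of weight systems for virtual knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that every rational weight system on arrow diagrams comes from a finite type invariant of virtual knots in the sense of Goussarov, Polyak, and Viro. Bar-Natan, Halacheva, Leung, and Roukema conjectured this for eighteen versions of virtual knot theory, and we settle all eighteen. On classical knots, our universal invariant is the image of the Kontsevich integral. We also prove the formula for the unknot conjectured by Bar-Natan and Haviv. The main step is a separation of the two tensor factors of the universal $R$-matrix, similar to one in the biquantization of Lie bialgebras.*

**Key words:** *virtual knot, finite type invariant, arrow diagram, Lie bialgebra, quantization.*

## Introduction

Virtual knots, introduced by Kauffman [Kau99], are Gauss diagrams considered up to Reidemeister moves, with no requirement of planarity. Goussarov, Polyak, and Viro [GPV00] defined their finite type invariants by taking alternating sums over deletions of arrows. An invariant of degree $n$ has a weight system, which is a linear form on a space of arrow diagrams with $n$ arrows; see [Pol00] and [Oht02, Section 2.7].

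For classical knots, Kontsevich's theorem [Kon93] says that every weight system comes from an invariant. Bar-Natan, Halacheva, Leung, and Roukema conjectured the same for virtual knots [BHLR11, Conjecture 1]. The virtual theory is sensitive to the choice of a skeleton and of a set of moves, so they also stated an "18 in 1" conjecture covering eighteen such choices [BHLR11, Conjecture 2]. They verified it by computer up to degree five.

The problem has long been expected to involve quantum groups. Haviv [Hav02] gave a diagrammatic version of the Etingof–Kazhdan quantization [EK96], and Brochier [Bro16] related virtual tangles to fiber functors. Analogues of the conjecture hold for pure virtual braids [BEER06], [Lee13] and for long w-knots [BD16]. The universal solution of the Yang–Baxter equation provided by [EK96], [EK98] directly handles two of the eighteen cases, namely round and long knots modulo the braid-like moves alone. The other cases involve moves between oppositely oriented strands, the removal of kinks, or a restriction on the direction of the arrows. The Yang–Baxter equation does not account for these.

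Our main result is that the conjecture holds in all eighteen cases. In particular, the dimensions of the spaces of rational finite type invariants of round and long virtual knots are determined by arrow diagrams.

Our second result concerns the universal $R$-matrix. We show that it can be written with all arrows pointing forward, and we compute its Drinfeld element, which is the exponential of a single arrow. This controls the failure of the cyclic moves and of the first Reidemeister move in all degrees.

Our third result identifies the restriction of our invariant to classical knots with the image of the Kontsevich integral. The proof also gives the formula for the unknot conjectured by Bar-Natan and Haviv; see [Hav02] and [Oht02].

The method shares a tool with Kassel and Turaev's biquantization [KT00]. They write the deformation parameter as a product $uv$ and assign one variable to each tensor factor of the $R$-matrix. They control the two factors by applying Drinfeld's maps $\delta^n$ to the hexagon identities. An arrow is likewise a product of two things, a tail and a head, which are loosely analogous to $u$ and $v$. The map $\delta^2$ has a component that collects the tails in one tensor factor and the heads in the other. We use this component twice, first to separate the factors of $R$ and then to compute the Drinfeld element. This settles the twelve cases with a third Reidemeister move. The other six are treated by a rewriting argument.

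The paper is organized as follows. Section 1 contains the definitions and Section 2 the statements. In Section 3 we study acyclic arrow diagrams and the map $\delta^2$. In Section 4 we recall the Etingof–Kazhdan twist and separate the factors of $R$. The Drinfeld element is computed in Section 5. The main theorem is proved in Sections 6 and 7, and Section 8 deals with classical knots. In the appendix we compute the dimensions in three of the theories.

All vector spaces and invariants are over $\mathbf Q$.

## 1. Virtual knots and arrow diagrams

**1.1. Diagrams.** An *arrow diagram* on an oriented 1-manifold, called the skeleton, is a finite set of arrows with distinct endpoints on the skeleton, considered up to isotopy. Its degree is the number of arrows. An arrow is *isolated* if its endpoints are consecutive. A *site* is a small arc of the skeleton containing no endpoint.

We often use diagrams on $n$ numbered intervals, called *strands*. Such a diagram $x$ can be inserted at $n$ disjoint sites or strands $i_1,\dots,i_n$, and the result is denoted $x_{i_1\dots i_n}$. In the product $xy$, the diagram $y$ comes first along each strand.

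On two strands we write symbolically $x=x'\otimes x''$ for the parts of $x$ lying on the first and second strands. Thus $xy=x'y'\otimes x''y''$. We also need the *skew product*
$$x\circ y=x'y'\otimes y''x''.$$

Let $r$ be the arrow with tail on strand 1 and head on strand 2, and set $t=r+r_{21}$. On one strand, let $\kappa$ be the arrow whose tail precedes its head, and let $\bar\kappa$ be the opposite arrow.

**1.2. Moves.** A *Gauss diagram* is an arrow diagram with a sign on each arrow. Arrows point from the upper branch of a crossing to the lower one. Write $\sigma^\pm$ for $r$ with the sign $\pm$.

The move R1 deletes an isolated arrow. The braid-like move R2b and the cyclic move R2c are
$$\sigma^\pm\sigma^\mp=1\qquad\text{and}\qquad \sigma^\pm\circ\sigma^\mp=1 .$$
A move R3 involves three arrows $i\to j$, $i\to k$, $j\to k$ and reverses the order of the two endpoints at each site. There are eight such moves, one for each choice of signs. Six are braid-like (R3b) and two are cyclic (R3c). The positive move is
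$$\sigma^+_{ij}\sigma^+_{ik}\sigma^+_{jk}=\sigma^+_{jk}\sigma^+_{ik}\sigma^+_{ij}.\tag{1.1}$$

It is well known that (1.1) and R2b imply R3b, and that together with R2c they imply R3c; cf. [Pol10]. Indeed, choose one of the three arrows. On both sides of the move, attach two arrows of the opposite sign, one just outside each of the two positions that the chosen arrow takes. Cancelling by R2 gives the move with that sign reversed. All auxiliary arrows are again of the form $i\to j$, $i\to k$, or $j\to k$.

**1.3. The eighteen theories.** Following [BHLR11], a *theory* consists of three choices.

(i) The diagrams are *round* (on a circle), *long* (on a line), or *descending* (on a line, with each tail preceding its head).

(ii) The moves of types 2 and 3 are *standard* (all of them), *braid-like* (R2b and R3b), or *R2 only* (R2b and R2c).

(iii) The move R1 is allowed or not.

The usual round and long virtual knots correspond to the standard moves together with R1.

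Consider the following relations on unsigned diagrams:
$$[r_{ij},r_{ik}]+[r_{ij},r_{jk}]+[r_{ik},r_{jk}]=0,\tag{6T}$$
$$X_{ij}=0,\qquad\text{where } X=r^2-r\circ r.\tag{XII}$$
The relation FI sets to zero any diagram with an isolated arrow.

The graded space $\mathcal A$ of a theory is spanned by the arrow diagrams of the chosen kind. We impose 6T and XII in the standard case, 6T in the braid-like case, and XII in the case R2 only. We impose FI when R1 is allowed. In the descending case, 6T is imposed only for sites $i<j<k$, and XII only for $i<j$. The degree completion of $\mathcal A$ is denoted $\widehat{\mathcal A}$.

**1.4. Finite type invariants.** For a set $S$ of arrows of a Gauss diagram $G$, put
$$G_S=\sum_{T\subset S}(-1)^{|T|}\,(G\setminus T).$$
An invariant $\nu$ has *degree at most $n$* if $\nu(G_S)=0$ whenever $|S|>n$. For an arrow diagram $D$, let $[D]=G_S$, where $G$ is $D$ with positive signs and $S$ is the set of all its arrows.

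The *weight system* of an invariant $\nu$ of degree at most $n$ is the function $D\mapsto\nu([D])$ on diagrams of degree $n$. It is a linear form on the degree $n$ part of $\mathcal A$, and it vanishes exactly when $\nu$ has degree at most $n-1$; see [GPV00], [Pol00], [BHLR11].

**1.5. Definition.** *An expansion of a theory is an invariant $Z$ with values in $\widehat{\mathcal A}$ such that $Z(G_S)$ has no terms of degree less than $|S|$, and $Z([D])=D$ modulo terms of higher degree.*

Suppose that $Z$ is an expansion. If $W$ is a linear form on the degree $n$ part of $\mathcal A$, then $W\circ Z$ is an invariant of degree at most $n$ with weight system $W$. By induction on the degree, every finite type invariant is a finite sum of invariants of this form.

## 2. Statement of the main results

**2.1. Theorem.** *Each of the eighteen theories has an expansion. Consequently, in each theory, every weight system of degree $n$ comes from an invariant of degree at most $n$.*

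Theorem 2.1 is proved in Section 6 for the standard and braid-like theories, and in Section 7 for the others.

**2.2. Forward diagrams.** Order the points of $n$ strands by running through strand 1, then strand 2, and so on. A diagram is *forward* if each tail precedes its head. A relation 6T is *forward* if its diagrams are forward and $i<j<k$.

**2.3. Theorem.** *There is a series $R=\alpha\otimes\beta=1+r+\cdots$ of forward diagrams on two strands such that, modulo forward relations 6T,*
$$R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12},\tag{2.1}$$
$$\bigl(e^{\kappa_1}R^{-1}e^{-\kappa_1}\bigr)\circ R=R\circ\bigl(e^{\kappa_1}R^{-1}e^{-\kappa_1}\bigr)=1,\tag{2.2}$$
$$\beta\,e^{-\kappa}\,\alpha=1.\tag{2.3}$$

In (2.3), the two strands of $R$ are joined into one, with $e^{-\kappa}$ between them. In the standard and braid-like theories, our expansion $Z$ is obtained by substituting $R^{\pm1}$ for each arrow $\sigma^\pm$.

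**2.4. The Kontsevich integral.** Let $Z^K$ be the Kontsevich integral of framed oriented tangles [LM96], [KT98]. We normalize it as a functor. Thus its value on the trivial long knot is $1$, whereas its value on the zero-framed round unknot $O$ is nontrivial. Let $\iota$ replace each chord by the sum of its two orientations. This map sends the four-term relation to a consequence of 6T [Pol00].

**2.5. Theorem.** *(a) In the standard round and long theories with R1, we have $Z(K)=\iota Z^K(K)$ for every classical knot $K$.*

*(b) Modulo 6T alone, $\iota Z^K(O)$ is the closure of $\exp\bigl((\bar\kappa-\kappa)/2\bigr)$.*

Part (b) is the conjecture of Bar-Natan and Haviv.

**2.6. Corollary.** *(a) A finite type invariant of a braid-like theory with R1 is also invariant under the cyclic moves.*

*(b) If a Vassiliev invariant of order at most $n$ extends to a finite type invariant of long (resp. round) virtual knots, then it has such an extension of degree at most $n$.*

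Theorem 2.5 and Corollary 2.6 are proved in Section 8.

## 3. Acyclic diagrams and the map $\delta^2$

We work with a class of arrow diagrams for which a basis is known. All spans and bases in Sections 3–5 are understood degree by degree.

**3.1. The algebras $\mathcal U_n$.** A Drinfeld–Yetter module over a Lie bialgebra $\mathfrak b$ is an object $V$ with a Lie action $\mathfrak b\otimes V\to V$ and a Lie coaction $V\to\mathfrak b\otimes V$. They satisfy the compatibility axiom which, for finite-dimensional $\mathfrak b$, makes $V$ a module over the double [EK98].

Consider the linear symmetric monoidal category freely generated by a Lie bialgebra and $n$ Drinfeld–Yetter modules $V_1,\dots,V_n$. Grade its morphisms by the total number of actions and brackets. Let $\mathcal U_n$ be the completed algebra of endomorphisms of $V_1\otimes\cdots\otimes V_n$.

A *time order* on a diagram on $n$ strands is a total order of its endpoints that increases along each strand and puts each tail before its head. A diagram is *acyclic* if it has a time order. It then defines an element of $\mathcal U_n$: read each tail as a coaction and each head as an action. A diagram is *normal* if, on each strand, all tails precede all heads. Normal diagrams are acyclic.

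We use the following result of Enriquez [Enr01], [Enr05], in the form given by Appel and Toledano Laredo [AT19].

**3.2. Theorem.** *The normal diagrams form a basis of $\mathcal U_n$.*

Call a relation 6T *acyclic* if its three sites and its other endpoints admit a time order with $i<j<k$. Such a relation holds in $\mathcal U_n$, by the usual proof of the classical Yang–Baxter equation. The comodule axiom at $i$ turns the first commutator into a term with a cobracket. The module axiom at $k$ turns the third into a term with a bracket. The compatibility axiom at $j$ turns the second into minus the sum of these two terms.

Divide the strands into consecutive groups of sizes $p_1,\dots,p_m$. An acyclic diagram is *separated* if no arrow goes from a later group to an earlier one. The separated diagrams span a subalgebra $\mathcal U_{p_1|\cdots|p_m}$ of $\mathcal U_n$. For groups of size one, separated means forward.

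**3.3. Lemma.** *(a) The separated normal diagrams form a basis of $\mathcal U_{p_1|\cdots|p_m}$.*

*(b) All linear relations between separated diagrams follow from acyclic relations 6T whose time order runs through the groups successively.*

*(c) An identity in $\mathcal U_{p_1|\cdots|p_m}$ remains valid when its groups of strands are inserted into a larger acyclic diagram at $m$ increasing instants of a time order.*

*Proof.* A separated diagram has a time order running through the groups successively. Suppose that a head is immediately followed on its strand by a tail. We may move this tail in the time order so that it immediately follows the head. The two arrows have the form $i\to j$ and $j\to k$ with $i<j<k$, and 6T gives
$$r_{jk}r_{ij}=r_{ij}r_{jk}+[r_{ij},r_{ik}]+[r_{ik},r_{jk}].\tag{3.1}$$
Each diagram on the right inherits a time order running through the groups successively. It has fewer pairs consisting of a head and a later tail. Repeating (3.1) therefore expresses the original diagram through separated normal diagrams. By Theorem 3.2, this proves (a) and (b).

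After an insertion as in (c), the relations in (b) are still acyclic. This proves (c). ∎

We call this procedure *normal ordering*. It never puts a tail on a strand that had none. Lemma 3.3 (b) with $m=1$ also shows that $\mathcal U_n$ maps to the algebra of all arrow diagrams on $n$ strands modulo 6T.

**3.4. Definition of $\delta^2$.** The coproduct $\Delta_0$ doubles a strand and sums over all ways of lifting its endpoints to the two copies. It corresponds to the tensor product of modules. The counit $\varepsilon$ deletes a strand without endpoints and kills all other diagrams. As in [KT00, Section 3], set
$$\delta^2(x)=\Delta_0(x)-x\otimes1-1\otimes x+\varepsilon(x)\,1\otimes1 .$$
This is the sum of the lifts in which both copies receive an endpoint. We may apply $\delta^2$ to any one strand.

**3.5. Lemma.** *Suppose that $\delta^2$, applied to strand $s$, kills $x\in\mathcal U_n$. Then no normal diagram occurring in $x$ has both a tail and a head on strand $s$. In particular, $\delta^2$ is injective on the part of $\mathcal U_1$ of positive degree.*

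*Proof.* All lifts of a normal diagram are normal. Keep the terms of $\delta^2(x)$ in which the first copy of $s$ carries only tails and the second only heads. A diagram with both kinds of endpoints on $s$ has exactly one such lift, and it is recovered by joining the two copies. The other diagrams contribute nothing. Now apply Theorem 3.2. ∎

**3.6. Lemma.** *In $\mathcal U_{1|1}$ we have*
$$[\kappa_1,r]=X=-[\kappa_2,r].\tag{3.2}$$
*The element $\kappa_1+\kappa_2$ is central in $\mathcal U_2$.*

*Proof.* Take 6T with adjacent sites $i<j$ on strand 1 and with $k$ on strand 2. Two terms in the first two commutators cancel, leaving $[\kappa_1,r]$. The third commutator is $-X$.

Next take $i$ on strand 1 and adjacent sites $j<k$ on strand 2. The first commutator is $-X$, and the other two add up to $-[\kappa_2,r]$. This proves (3.2).

The commutator of $\kappa_1+\kappa_2$ with an acyclic diagram is a sum over its endpoints. The two terms belonging to one arrow replace that arrow by $[\kappa_1+\kappa_2,r]$. Their sum vanishes by (3.2) and Lemma 3.3 (c). ∎

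## 4. Separating the factors of the $R$-matrix

**4.1. The Etingof–Kazhdan twist.** Fix a rational Drinfeld associator $\Phi$ [Dri90]. The twist of [EK96] is given by a universal formula; see [EK98], [Enr05], and [AT18, Section 6]. Precisely, there is an element $J=1+r/2+\cdots$ of $\mathcal U_2$ such that $(\varepsilon\otimes\mathrm{id})J=(\mathrm{id}\otimes\varepsilon)J=1$ and
$$\Phi(t_{12},t_{23})\,(\Delta_0\otimes\mathrm{id})(J)\,J_{12}=(\mathrm{id}\otimes\Delta_0)(J)\,J_{23}.\tag{4.1}$$
Some references use $r_{21}$ in place of $r$. One passes between the conventions by replacing $J$ with $J_{21}$, since $\Phi_{321}=\Phi^{-1}$.

Set
$$\Delta(x)=J^{-1}\Delta_0(x)J,\qquad R=J_{21}^{-1}e^{t/2}J=1+r+\cdots .$$
The element $t$ commutes with every doubled strand. Drinfeld's twisting [Dri89b] turns this fact and the hexagon axioms into
$$R\,\Delta(x)=\Delta^{\rm op}(x)\,R,\tag{4.2}$$
$$(\Delta\otimes\mathrm{id})R=R_{13}R_{23},\qquad(\mathrm{id}\otimes\Delta)R=R_{13}R_{12}.\tag{4.3}$$
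In (4.2), $x$ may have further strands on which $\Delta$ does not act. These identities imply (2.1) in $\mathcal U_3$. We also have
$$R_{21}R=J^{-1}e^{t}J.\tag{4.4}$$

For a finite-dimensional Lie bialgebra, the two factors of $R$ lie in the two halves of the quantum double [EK96]. The two-variable refinement of this fact is [KT00, Lemma 9.2]. We need the following version for diagrams.

**4.2. Proposition.** *The element $R$ belongs to $\mathcal U_{1|1}$.*

*Proof.* The assertion holds in degrees $0$ and $1$. Let $n\ge2$, and assume it in degrees less than $n$. Expand the degree $n$ part of $R$ in normal diagrams. Let $B$ be the sum of the terms having an arrow from strand 2 to strand 1. We show that $B=0$.

(i) The first identity in (4.3) reads
$$(\Delta_0\otimes\mathrm{id})R=J_{12}R_{13}R_{23}J_{12}^{-1}.$$
The subalgebra $\mathcal U_{2|1}$ contains $J_{12}$ and the components of $R_{13}$ and $R_{23}$ of degree less than $n$. Taking degree $n$, we obtain
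$$(\delta^2\otimes\mathrm{id})B=(\Delta_0\otimes\mathrm{id})B-B_{13}-B_{23}\in\mathcal U_{2|1}.$$
The left-hand side consists of normal diagrams with an arrow from strand 3 to strand 1 or 2. Hence it is zero. The second identity in (4.3) similarly gives $(\mathrm{id}\otimes\delta^2)B=0$.

By Lemma 3.5, no strand of a diagram in $B$ carries both a tail and a head. Therefore *all* arrows in $B$ go from strand 2 to strand 1.

(ii) Take the degree $n+1$ part of (2.1). The component of $R$ of degree $n+1$ cancels, and we find
$$[B_{12},r_{13}+r_{23}]+[r_{12},B_{13}+B_{23}]+[r_{13},B_{23}]+[B_{13},r_{23}]\in\mathcal U_{1|1|1}.\tag{4.5}$$
Let $\pi$ be the projection onto the normal diagrams consisting of one arrow from strand 2 to strand 1 and $n$ arrows from strand 3 to strand 1. It kills $\mathcal U_{1|1|1}$.

The first commutator in (4.5) has no tail on strand 3, and the next two have no tail on strand 2. So $\pi$ kills these three. It also kills $r_{23}B_{13}$, which is normal and has a head on strand 3. Thus $\pi(B_{13}r_{23})=0$.

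To compute this projection, use (3.1) to move the head on strand 3 past the $n$ tails, one at a time. The terms $[r_{ij},r_{ik}]$ have two tails on strand 2. These tails remain there under further normal ordering, because strand 2 has no heads. Such terms are killed by $\pi$.

The terms $[r_{ik},r_{jk}]$ are normal. Each is the difference between placing the head of the arrow from strand 2 just after and just before a head of $B_{13}$. Their sum telescopes, so that
$$0=\pi(B_{13}r_{23})=r_{21}B_{13}-B_{13}r_{21}.$$
The head of $r_{21}$ is last on strand 1 in the first product and first in the second. The two products therefore involve disjoint sets of normal diagrams. Hence $B=0$. ∎

## 5. The Drinfeld element

Write $R=\alpha\otimes\beta$ and $R^{-1}=\bar\alpha\otimes\bar\beta$. Different copies of $R$ carry subscripts $a,b,c,d$.

By Proposition 4.2 and Lemma 3.3 (c), the operation $y\mapsto\beta y\alpha$ is well defined on $\mathcal U_1$, and on any one strand of $\mathcal U_n$. It is the identity plus terms that raise the degree, so it is bijective. Define $w\in\mathcal U_1$ by
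$$\beta\,w\,\alpha=1.\tag{5.1}$$

The next lemma adapts identities of Drinfeld [Dri89a]. Its proof avoids the antipode, which does not preserve acyclic diagrams.

**5.1. Lemma.** *We have*
$$\bar\alpha\,w\,\alpha\otimes\beta\bar\beta=w\otimes1\quad\text{in }\mathcal U_{1|1},\tag{5.2}$$
$$\Delta(w)=(R_{21}R)^{-1}(w\otimes w)\quad\text{in }\mathcal U_2.\tag{5.3}$$

*Proof.* By (2.1),
$$R_{23}^{-1}R_{12}R_{13}=R_{13}R_{12}R_{23}^{-1}$$
in $\mathcal U_{1|1|1}$. Join the end of strand 1 to the beginning of strand 2, with $w$ between them. Lemma 3.3 (c) gives
$$\bar\alpha\,\beta_a w\alpha_a\,\alpha_b\otimes\bar\beta\beta_b=\beta_a\,\bar\alpha w\alpha_b\,\alpha_a\otimes\beta_b\bar\beta .$$
By (5.1), the left-hand side is $R^{-1}R=1$. Thus the operation $y\mapsto\beta y\alpha$ on the first strand sends both sides of (5.2) to $1$. This proves (5.2).

The element $(\Delta\otimes\Delta)R$ lies in $\mathcal U_{2|2}$. It defines a bijection $L(Y)=\Delta(\beta)\,Y\,\Delta(\alpha)$ of $\mathcal U_2$. Applying $\Delta$ to (5.1) gives $L(\Delta(w))=1$. It remains to show that $L(Y)=1$ for $Y=R^{-1}R_{21}^{-1}(w\otimes w)$.

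By (4.3), we have $(\Delta\otimes\Delta^{\rm op})R=R_{13}R_{14}R_{23}R_{24}$ in $\mathcal U_{2|2}$. Using (4.2), we obtain
$$\begin{aligned}
R\,L(Y)&=\Delta^{\rm op}(\beta)\,(\bar\beta w\otimes\bar\alpha w)\,\Delta(\alpha)\\
&=\beta_a\,(\beta_c\bar\beta)\,w\,\alpha_a\alpha_b\ \otimes\ \beta_b\beta_d\,(\bar\alpha w\alpha_c)\,\alpha_d .
\end{aligned}$$
This expression has the time order
$$\alpha_b,\quad\alpha_a,\quad\alpha_d,\quad w,\quad(\bar\alpha w\alpha_c),\quad(\beta_c\bar\beta),\quad\beta_a,\quad\beta_d,\quad\beta_b .$$
We may therefore apply (5.2) to the two parenthesized factors. Then (5.1) gives
$$R\,L(Y)=\beta_aw\alpha_a\,\alpha_b\otimes\beta_b\,\beta_dw\alpha_d=\alpha_b\otimes\beta_b=R .$$
Hence $L(Y)=1$. ∎

**5.2. Proposition.** *We have $w=e^{-\kappa}$.*

*Proof.* Clearly $\Delta_0(\kappa)=\kappa_1+\kappa_2+t$. By Lemma 3.6 and (4.4),
$$\Delta(e^\kappa)=(e^\kappa\otimes e^\kappa)\,R_{21}R .$$
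Together with (5.3), this shows that $z=e^\kappa w$ satisfies $\Delta(z)=z\otimes z$.

Suppose that $z\ne1$, and let $x$ be the nonzero component of $z-1$ of lowest degree. This degree is positive. Since $J$ has constant term $1$, the equality $\Delta(z)=z\otimes z$ gives $\delta^2(x)=0$. This contradicts Lemma 3.5. ∎

**5.3. Proof of Theorem 2.3.** By Proposition 4.2, $R$ is a series of forward diagrams, and it satisfies (2.1). Proposition 5.2 turns (5.1) into (2.3). It turns (5.2) into
$$\bigl(e^{\kappa_1}R^{-1}e^{-\kappa_1}\bigr)\circ R=1 .$$
The skew product is well defined on $\mathcal U_{1|1}$ by Lemma 3.3 (c), and it is associative. Since $R$ has constant term $1$, its left inverse is also a right inverse. This gives (2.2). By Lemma 3.3 (b), all three identities follow from forward relations 6T. ∎

## 6. Proof of Theorem 2.1 (I)

We first treat the kink in which the head comes before the tail. Here we work with all arrow diagrams modulo 6T, acyclic or not.

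**6.1. Lemma.** *Modulo 6T and FI, we have $\alpha\beta=1$.*

*Proof.* Let $S_0$ reverse a strand and multiply by $-1$ for each endpoint on it. Both $S_0$ and $\Delta_0$ preserve 6T, and $S_0$ is an antipode for $\Delta_0$. Put
$$q=S_0(J')J'',\qquad S(x)=q^{-1}S_0(x)\,q .$$
Write $\Delta(x)=x_{(1)}\otimes x_{(2)}$. Apply $S_0\otimes\mathrm{id}$ to $J\Delta(x)=\Delta_0(x)J$ and multiply the two factors. This gives $S_0(x_{(1)})\,q\,x_{(2)}=\varepsilon(x)q$, that is,
$$S(x_{(1)})\,x_{(2)}=\varepsilon(x).$$

Applied to $(\Delta\otimes\mathrm{id})R=R_{13}R_{23}$, this yields $(S\otimes\mathrm{id})R=R^{-1}$. Applied to $(\mathrm{id}\otimes\Delta)R^{-1}=R_{12}^{-1}R_{13}^{-1}$, it yields $(\mathrm{id}\otimes S)R^{-1}=R$. Hence $(S\otimes S)R=R$.

The map $S$ reverses products, and $S_0(\kappa)=\bar\kappa$. Applying $S$ to (2.3), we get
$$\alpha\;q^{-1}e^{-\bar\kappa}q\;\beta=1 .$$
Modulo FI, we may replace $e^{-\bar\kappa}$ by $1$. ∎

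**6.2. The standard and braid-like theories.** For a Gauss diagram $G$, define $Z(G)\in\widehat{\mathcal A}$ by substituting $R^{\pm1}$ for each arrow $\sigma^\pm$, with the first strand at the tail. This is the usual formula for a universal quantum invariant [Law89], without factors at maxima and minima.

Since $R^{\pm1}-1=\pm r+\cdots$, the map $Z$ satisfies the two degree conditions of Definition 1.5. If $G$ is descending, then the substitution takes forward diagrams to descending diagrams. Likewise, inserting a forward relation at increasing sites gives a permitted relation. So Theorem 2.3 is available in all twelve theories. We now check the moves.

*The moves R2b and R3b.* Invariance under R2b is immediate. Invariance under (1.1) follows from (2.1). By Section 1.2, this gives all moves R3b.

*The moves R2c and R3c.* Suppose that XII holds in $\mathcal A$. By (3.2), the arrow $\kappa$ then commutes with every endpoint. We may therefore omit the exponentials from (2.2), which gives
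$$R^{-1}\circ R=R\circ R^{-1}=1 .$$
This proves invariance under R2c. Invariance under R3c follows from Section 1.2. In the descending case, the auxiliary diagrams used there are descending.

*The move R1.* Suppose that FI holds in $\mathcal A$. Then XII holds by (3.2), so $Z$ is invariant under R2c, even in a braid-like theory.

A positive isolated arrow whose tail comes first contributes $\beta\alpha$. This is $1$ by (2.3) and FI. One whose head comes first contributes $\alpha\beta$, which is $1$ by Lemma 6.1. The latter case does not occur in descending theories. To remove a negative isolated arrow, insert inside it a positive isolated arrow of the same direction, and cancel the pair by R2c.

Thus $Z$ is an expansion in these twelve theories. ∎

**6.3. Remark.** The construction is local. The same proof gives expansions for virtual links and tangles with any skeleton, modulo the standard or braid-like moves, with or without R1. These expansions commute with disjoint union and with joining the ends of strands.

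## 7. Completion of the proof of Theorem 2.1

We now consider the six theories with R2 only. Since 6T is unavailable, we use a normal form for XII. For permutations, the corresponding equivalence relation was studied by Stanley [Sta12].

**7.1. Bonds.** A *bond* is a pair of arrows with consecutive tails and consecutive heads. It is *parallel* if it has the form $r^2$, and *antiparallel* if it has the form $r\circ r$. To *switch* a bond is to pass from one form to the other.

Let $A$ be a bond and let $\epsilon,\eta$ be signs. A *neighbour of type $(\epsilon,\eta)$* of $A$ is an arrow or a bond, disjoint from $A$, placed as follows. Its tails immediately follow those of $A$ if $\epsilon=+$, and immediately precede them if $\epsilon=-$. Its heads are placed in the same way according to $\eta$.

The *preferred form* of $A$ is parallel if $A$ has a neighbour of type $(+,+)$ or $(-,-)$, and antiparallel otherwise. It does not depend on the form of $A$ itself. A bond is *bad* if it is not in its preferred form.

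**7.2. Lemma.** *(a) Switching a bond disjoint from $A$ does not change the preferred form of $A$.*

*(b) A bad bond shares no arrow with another bond and contains no isolated arrow.*

*(c) Switching a bad bond lowers the number of bad bonds by one.*

*Proof.* Number the endpoints consecutively. Let the tails of $A$ be $i,i+1$ and its heads $j,j+1$.

(a) Switching is an involution. It therefore suffices to show that a neighbour of a given type still exists after we switch a bond $B$ disjoint from $A$. By symmetry, consider a neighbour $N$ of type $(+,+)$.

If $B=N$, or if $B$ is disjoint from $N$, there is nothing to prove. If $N$ is an arrow of $B$, then $B$ has tails $i+2,i+3$ and heads $j+2,j+3$. So $B$ is itself a neighbour. Finally, suppose that $N$ is a bond sharing exactly one arrow with $B$. Then $B$ has tails $i+3,i+4$ and heads $j+3,j+4$. The other arrow of $N$ is $i+2\to j+2$, and it remains a neighbour.

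(b) Neighbours of types $(+,+)$ and $(+,-)$ cannot coexist. Otherwise, the head of the arrow starting at $i+2$ would both follow and precede $j,j+1$ within one run of consecutive heads. This is impossible even on a circle, since such a run does not fill the circle. By symmetry, a neighbour of type $(+,-)$ or $(-,+)$ excludes both $(+,+)$ and $(-,-)$.

Suppose that $A$ shares an arrow with another bond. The other arrow of that bond is a neighbour of $A$. Its two signs are equal if $A$ is parallel, and different if $A$ is antiparallel. In either case, $A$ is in its preferred form.

Suppose that $A$ contains an isolated arrow. Then $A$ is antiparallel, and its two tails are adjacent to its two heads. If the tails come first, then $i+2$ is a head and $j-1$ is a tail. This excludes neighbours of types $(+,+)$ and $(-,-)$. The case where the heads come first is symmetric. So $A$ is not bad.

(c) By (b), the other bonds are disjoint from the switched bond. By (a), they keep their status. A newly created bond shares an arrow with the switched bond, so it is not bad by (b). ∎

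**7.3. The deformed relations.** Let $\widehat{\mathcal D}$ be the completed space freely spanned by the arrow diagrams of the chosen kind. Write $r^{\circ n}$ for the $n$-th skew power of $r$, and put
$$\xi=\sum_{n\ge2}(-1)^n\,(r^n-r^{\circ n})=X+\cdots .$$
Let $I\subset\widehat{\mathcal D}$ be the closed span of the following *relations*. We take all series obtained by substituting $\xi$ for one arrow of a diagram. If R1 is allowed, we also take all diagrams with an isolated arrow.

A diagram is *reduced* if it has no bad bond and, when R1 is allowed, no isolated arrow.

**7.4. Lemma.** *The reduced diagrams form a topological basis of $\widehat{\mathcal D}/I$.*

*Proof.* We argue as in the diamond lemma [Ber78]. It suffices to work modulo diagrams of degree greater than an arbitrary bound. Say that $D'$ is *smaller* than $D$ if it has higher degree, or if it has the same degree and fewer bad bonds.

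By Lemma 7.2 (c), each relation of the first kind is, up to sign,
$$\rho(D,A)=D+\text{smaller diagrams},$$
where $A$ is a bad bond of $D$. Every pair $(D,A)$ occurs, as one sees by collapsing $A$ to an arrow. Thus the leading diagrams of the relations are exactly the nonreduced diagrams.

We claim that two relations with the same leading term $D$ differ by a combination of relations with smaller leading diagrams.

First let $A$ and $B$ be distinct bad bonds of $D$. They are disjoint by Lemma 7.2 (b). Collapse both to arrows, substitute $\xi$ for both, and choose the sign so that $D$ has coefficient $1$. Expanding the series at $B$ writes this element as $\rho(D,A)$ plus relations with smaller leading diagrams, by Lemma 7.2 (a) and (c). Expanding at $A$ gives the same statement with $\rho(D,B)$. Subtracting proves the claim in this case.

Next suppose that R1 is allowed, and that $D$ has both a bad bond $A$ and an isolated arrow. This arrow is not in $A$, so it is isolated in every term of $\rho(D,A)$. Hence $\rho(D,A)-D$ is a combination of smaller relations of the second kind. The claim follows.

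Choose one relation for each nonreduced diagram. By the claim and induction, the chosen relations span $I$. They are triangular with leading coefficients $1$. So the reduced diagrams form a basis of the quotient. ∎

**7.5. The theories with R2 only.** Define $N:\widehat{\mathcal D}\to\widehat{\mathcal A}$ by expressing an element through reduced diagrams modulo $I$, and then taking their classes in $\widehat{\mathcal A}$. The map $N$ kills $I$ and does not lower degrees. The lowest part of each relation is XII or FI. Hence $N(D)=D$ modulo terms of higher degree.

Define $Z'(G)\in\widehat{\mathcal D}$ by the substitutions
$$\sigma^+\mapsto1+r,\qquad\sigma^-\mapsto\sum_{n\ge0}(-1)^n r^{\circ n}.$$
The two series are inverse for the skew product, so $Z'$ is invariant under R2c. The second series equals $(1+r)^{-1}-\xi$, so $Z'$ is invariant under R2b modulo $I$. Substituting $r^{\circ n}$ with $n\ge1$ for an isolated arrow produces an isolated arrow. Thus $Z'$ is also invariant under R1 modulo $I$, when that move is allowed.

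Clearly $Z'(G_S)$ has no terms of degree less than $|S|$, and $Z'([D])=D$. Therefore $G\mapsto N(Z'(G))$ is an expansion. This completes the proof of Theorem 2.1. ∎

## 8. Proofs of Theorem 2.5 and Corollary 2.6

**8.1. A functor on framed tangles.** We twist the Kontsevich integral by $J$; compare [Hav02] and [Bro16].

Let $\mathbf C$ be the category whose objects are words in $+$ and $-$, and whose morphisms are series of chord diagrams on oriented 1-manifolds modulo the four-term relation. The associator $\Phi$ makes it a ribbon category. Its braiding is $Pe^{t/2}$, where $P$ is the transposition. Its twist on $+$ is $e^{C/2}$, where $C$ is an isolated chord. The associated functor on framed tangles is $Z^K$ [LM96], [KT98].

Let $\mathbf V$ be the analogous strict monoidal category of arrow diagrams modulo 6T. Doubling and reversing the strands of $J$ gives an isomorphism $J_{Y,Y'}$ for each pair of words. By the invariance of $t$, these isomorphisms are natural with respect to the morphisms of $\mathbf C$. By (4.1), they make $\iota:\mathbf C\to\mathbf V$ a strong monoidal functor.

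Compose it with $Z^K$ and conjugate by the monoidal structure maps. We obtain a strict monoidal functor $F$ from framed tangles to $\mathbf V$. The conjugation is trivial on words of length at most one. Hence $F=\iota Z^K$ on links and long knots. On a positive crossing of upward strands, $F$ takes the value
$$J^{-1}Pe^{t/2}J=PR .$$

**8.2. Proof of Theorem 2.5.** Close an upward strand on the right by a cap and a cup. The values of $F$ on this cap and cup multiply to a series $g$ on the closing arc.

Closing the right strand of a positive crossing gives a positive twist. Since $\iota(C)=\kappa+\bar\kappa$, we have
$$\beta\,g\,\alpha=e^{(\kappa+\bar\kappa)/2}.$$
By the invariance of $t$, the element $\kappa+\bar\kappa$ commutes with every endpoint. Moreover, $y\mapsto\beta y\alpha$ is bijective on series of arrow diagrams modulo 6T. Comparison with (2.3) therefore gives
$$g=e^{-\kappa}\,e^{(\kappa+\bar\kappa)/2}=e^{(\bar\kappa-\kappa)/2}.$$
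The unknot is the closure of one trivial strand. This proves (b).

Present a round classical knot $K$ as the closure of a braid. For a long knot, close all strands but the leftmost. Then $F(K)$ is obtained by placing $R^{\pm1}$ at the crossings and $g$ on the closing arcs. Modulo FI we have $g=1$, so $F(K)=Z(K)$. This proves (a). ∎

**8.3. Proof of Corollary 2.6.** (a) Every finite type invariant factors through $Z$. We showed in Section 6.2 that $Z$ is invariant under the cyclic moves whenever FI is imposed.

(b) Write the extension as $W\circ Z$, where $W$ is a linear form on $\mathcal A$ supported in finitely many degrees. By Theorem 2.5 (a), its restriction to classical knots is $W\circ\iota\circ Z^K$. By the universality of the Kontsevich integral, the order of a nonzero invariant of this form is the highest degree in which $W\circ\iota$ is nonzero. Thus $W\circ\iota$ vanishes in degrees greater than $n$. Truncating $W$ at degree $n$ gives the required extension. ∎

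## Appendix. Dimensions in three theories

We consider three theories without R1. By Theorem 2.1, the dimension of $\mathcal A$ in degree $n$ equals that of the space of invariants of degree at most $n$ modulo those of lower degree.

**A.1. Descending knots with braid-like moves.** By Lemma 3.3, we have $\widehat{\mathcal A}=\mathcal U_1$. A normal diagram on one strand is determined by a permutation. Hence Theorem 3.2 gives the dimension $n!$. The upper bound $n!$ was obtained in [BHLR11].

**A.2. Long and descending knots with R2 only.** Let $d_m$ be the number of diagrams with $m$ arrows. Thus $d_m=(2m)!/m!$ in the long case and $d_m=(2m-1)!!$ in the descending case.

The proof of Lemma 7.4, with $X$ in place of $\xi$, shows that the reduced diagrams form a basis of $\mathcal A$. Consider diagrams of degree $n$ with $k$ marked bad bonds. By Lemma 7.2, collapsing these bonds is a bijection onto the diagrams of degree $n-k$ with $k$ marked arrows. By inclusion and exclusion, the dimension in degree $n$ is
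$$\sum_{0\le k\le n/2}(-1)^k\binom{n-k}{k}\,d_{n-k}.$$
For $n=1,\dots,5$, this gives $2,10,96,1332,23880$ in the long case and $1,2,9,63,570$ in the descending case. These are the values computed in [BHLR11].
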